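# Convolvers and pseudomeasures on semisimple groups: Herz's problem in rank two

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A convolver of a locally compact group $\Gamma$, for an exponent $1<p<\infty$, is a bounded operator on $L^p(\Gamma)$ which commutes with the right translations. The convolvers form a Banach algebra $CV_p(\Gamma)$. It contains the weak\* closed span $PM_p(\Gamma)$ of the left translations, called the algebra of $p$-pseudomeasures. For $p=2$ the two algebras coincide, by the commutation theorem for the regular representation. Whether they coincide for $p\neq2$ is a problem going back to Herz [H2]; see also [De], [DS].

Herz proved the equality for amenable groups. Cowling [C] and Daws and Spronk [DS] extended it to groups with the approximation property (AP) of Haagerup and Kraus, among them the simple Lie groups of rank one. These proofs multiply the kernel of a convolver by Herz–Schur multipliers which tend to $1$.

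In higher rank that method is not available. The AP fails for $SL_3$ over a local field (Lafforgue and de la Salle [LS]), and for all simple Lie groups with finite centre and real rank at least two (Haagerup and de Laat [HL]). Vergara [V] showed that the $L^p$ version of the AP fails for these Lie groups too. As far as we know, Herz's problem has remained open for every group without the AP, the basic case being $SL_3(\mathbb R)$.

The main theorem of this article states that $CV_p(G)=PM_p(G)$ for a semisimple group $G$ of rank $r$ over a local field, provided that $r\le\max(p,p')$. Here $p'$ is the conjugate exponent. The consequences are given in Section 3.

First, the condition is empty when $r\le2$. So Herz's problem has a positive answer, for every $p$, for $SL_3$, $Sp_4$ and $G_2$ over any local field, for $SO_0(2,n)$ and $SU(2,n)$, and for their products. In particular the AP is not necessary for the equality.

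Next, for these groups the convolvers form the dual of the Figà-Talamanca–Herz algebra, and the bicommutant theorem holds on $L^p$. Finally, the equality passes to adelic groups such as $SL_3(\mathbb A)$.

For a simple group of rank $r\ge3$ the theorem covers $p\le r/(r-1)$ and $p\ge r$. We do not settle the other exponents $p\ne2$, and we do not treat lattices.

The plan of the proof resembles the way Delorme and Opdam estimate wave packets on an affine Hecke algebra ([DO], Section 6), following Harish-Chandra. They replace a coefficient by its constant term, treat the constant term by Fourier analysis on a torus, and bound the difference uniformly by means of a strict inequality between exponents. We use none of their theorems, but we apply three analogous steps to the factor that cuts off the kernel of a convolver.

The cutoff is the Abel factor $e^{-\varepsilon\sigma}$, where $\sigma$ is a length function coming from the Cartan decomposition. Its constant term is obtained by using the Iwasawa decomposition instead. It is a wave packet of unitary characters of the split torus, and therefore acts contractively on operators. The difference between the two factors is at most $\varepsilon$ times a certain defect. For $p<2$, the strict inequalities $1/p'<1/2<1/p$ and the convergence of the $c$-function integral make large defects exponentially unimportant. What remains is a sum over an $r$-dimensional cone, which gives an error $O(\varepsilon^{1-r/p'})$.

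The inequality behind this step, Theorem 5.1, is a weighted form of Herz's majorization principle [H1]. Related horospherical estimates in rank one are found in [CMS] and [I]. It applies only to kernels that are invariant under the group and have been regularized. This is why the failure of the AP is no obstacle.

Section 2 contains the preliminaries. Section 3 states the Main Theorem and derives its applications. Section 4 introduces the constant term, and Section 5 gives the proof. The Appendix derives the two estimates on $G$ that we need from classical facts on the $c$-function.

## 2. Convolvers and semisimple groups

All groups are locally compact and second countable, and all function spaces are complex.

### 2.1. Convolvers and pseudomeasures

Equip $\Gamma$ with a left Haar measure. Let $\lambda_p$ be the left regular representation on $L^p(\Gamma)$. The algebra $CV_p(\Gamma)$ is the commutant of the right translations.

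The space $B(L^p(\Gamma))$ is the dual of the projective tensor product $L^p(\Gamma)\widehat\otimes L^{p'}(\Gamma)$, and $PM_p(\Gamma)$ is the weak\* closure of the span of $\lambda_p(\Gamma)$. We use four elementary facts.

**(a)** A bounded net that converges strongly converges weak\*.

**(b)** The integral of a compactly supported, strongly continuous function with values in $PM_p(\Gamma)$ lies in $PM_p(\Gamma)$. Indeed, by Fubini's theorem it is killed by the preannihilator of $PM_p(\Gamma)$.

**(c)** Transposition is an isometric weak\* homeomorphism from $CV_p(\Gamma)$ onto $CV_{p'}(\Gamma)$, and it takes $\lambda_p(g)$ to $\lambda_{p'}(g^{-1})$. So Herz's problem is the same for $p$ and $p'$.

**(d)** For a $\sigma$-finite measure space $X$, the map $A\mapsto1\otimes A$ from $B(L^p(\Gamma))$ to $B(L^p(X;L^p(\Gamma)))$ is weak\* continuous. Indeed, $\langle(1\otimes A)f,h\rangle$ is the pairing of $A$ with the Bochner integral $\int_Xf(x)\otimes h(x)\,dx$.

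### 2.2. The group $G$

From now on $G$ is either a connected semisimple Lie group with finite centre, or the group of points of a connected semisimple algebraic group over a local field. It is unimodular. Its rank $r$ is the dimension of a maximal split torus.

Let $P=MN$ be a minimal parabolic subgroup, and let $\bar N$ be the unipotent radical of the opposite parabolic. Let $K$ be a maximal compact subgroup in good position. In the non-Archimedean case this means the stabilizer of a special vertex in the apartment of $M$. We give $K$ mass $1$.

Let $\mu:M\to\mathfrak a$ be the usual logarithm map. Its kernel is $M\cap K$, and $\dim\mathfrak a=r$. Let $M^+$ be the inverse image of the closed positive chamber. Then $G=KP=KM^+K$.

Let $\delta(m)$ be the factor by which conjugation by $m\in M$ multiplies the Haar measure of $N$. Define
$$b(kmn)=\log\delta(m)\qquad(k\in K,\ m\in M,\ n\in N),$$
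$$\sigma(k_1mk_2)=\log\delta(m)\qquad(k_1,k_2\in K,\ m\in M^+).$$
Both functions are well defined and continuous, and
$$b(kgq)=b(g)+b(q)\qquad(k\in K,\ g\in G,\ q\in P).\tag{2.1}$$
The function $\sigma$ is nonnegative and proper, and $\sigma(g^{-1})=\sigma(g)$.

For real $s$, consider the spherical function
$$\varphi_s(g)=\int_Ke^{-sb(gk)}\,dk .$$
It is bi-$K$-invariant. Writing $x\in KP$ and using (2.1), we obtain
$$\int_Ke^{-sb(gkx)}\,dk=e^{-sb(x)}\varphi_s(g)\qquad(g,x\in G).\tag{2.2}$$

### 2.3. Admissible kernels

Let $H$ be a second group, possibly trivial, and put $E=L^p(H)$. Then $L^p(G\times H)=L^p(G;E)$.

**Definition 2.1.** For a norm continuous function $t:G\to B(E)$ and $e\in E$, put
$$\tau_e(g)=\max_{k\in K}\|t(gk)e\|,\qquad |t|_p=\sup_{\|e\|\le1}\|\tau_e\|_{L^p(G)}.$$
We call $t$ an *admissible kernel* if $|t|_p<\infty$.

Let $t$ be admissible and let $\theta$ be a bounded measurable function on $G\times G$. For $f\in C_c(G;E)$ we set
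$$t[\theta]f(y)=\int_G\theta(y,x)\,t(yx^{-1})f(x)\,dx .$$
By Minkowski's inequality this function lies in $L^p(G;E)$. We write $\|t[\theta]\|\in[0,\infty]$ for the $L^p$ operator norm, and keep the notation $t[\theta]$ for the bounded extension when it exists.

For $\phi\in C_c(G)$, let $\lambda(\phi)$ be left convolution by $\phi$ in the variable of $G$.

**Lemma 2.2.** *Let $T\in CV_p(G\times H)$ and $\phi\in C_c(G)$. Then $T\lambda(\phi*\phi)=t[1]$ for an admissible kernel $t$ with values in $CV_p(H)$.*

*Proof.* Write $R(x)F(y)=F(yx)$ for $x\in G$. For $\psi\in C_c(G)$ and $f\in C_c(G;E)$ we have
$$\lambda(\psi)f=\int_GR(x^{-1})\big(\psi\otimes f(x)\big)\,dx,\tag{2.3}$$
a Bochner integral in $L^p(G;E)$. Put $F_e=T(\phi\otimes e)$ and
$$t(g)e=\int_GF_e(z)\,\phi(z^{-1}g)\,dz .$$
Since $\|F_e\|_p\le\|T\|\|\phi\|_p\|e\|$, Hölder's inequality shows that $t$ is a bounded, norm continuous function with values in $B(E)$. Each $t(g)$ commutes with the right translations of $H$, because $T$ does.

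The operator $T$ commutes with $R(x)$. So (2.3), with $\psi=\phi$ and $f=\phi\otimes e$, gives
$$T\big((\phi*\phi)\otimes e\big)=\int_G\phi(x)R(x^{-1})F_e\,dx=t(\cdot)e .$$
Applying (2.3) again, now with $\psi=\phi*\phi$, we get $T\lambda(\phi*\phi)=t[1]$.

Finally let $\Phi(x)=\max_{k\in K}|\phi(xk)|$. Then $\tau_e\le\|F_e(\cdot)\|*\Phi$, so $|t|_p\le\|T\|\|\phi\|_p\|\Phi\|_1$. ∎

## 3. The Main Theorem and some applications

**Theorem 3.1 (Main Theorem).** *Let $G$ be as in 2.2, of rank $r$. Let $1<p<\infty$, and assume that $r\le\max(p,p')$.*

*(i) We have $CV_p(G)=PM_p(G)$. More precisely, every $T\in CV_p(G)$ belongs to the strong closure of*
$$\{\lambda_p(f): f\in C_c(G),\ \|\lambda_p(f)\|\le\|T\|\}.$$

*(ii) If $H$ is a group with $CV_p(H)=PM_p(H)$, then $CV_p(G\times H)=PM_p(G\times H)$.*

The proof occupies Sections 4 and 5. We draw the consequences first.

**Corollary 3.2.** *The equality $CV_p(\Gamma)=PM_p(\Gamma)$ holds in each of the following cases.*

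*(i) $\Gamma$ is a finite product of groups as in 2.2, each of rank at most $\max(p,p')$.*

*(ii) $\Gamma$ is a connected semisimple Lie group with finite centre whose simple factors have real rank at most $\max(p,p')$.*

*If these ranks are at most two, it holds for every $1<p<\infty$.*

*Proof.* Case (i) follows from Theorem 3.1 by induction on the number of factors.

In case (ii), $\Gamma=\Gamma'/Z$ with $\Gamma'$ as in (i) and $Z$ finite and central. Identify $L^p(\Gamma)$ with the range of the idempotent $e_Z=|Z|^{-1}\sum_{z\in Z}\lambda_p(z)$. If $T\in CV_p(\Gamma)$, then $Te_Z\in CV_p(\Gamma')=PM_p(\Gamma')$. Restriction to the range of $e_Z$ gives $T\in PM_p(\Gamma)$. ∎

Combining this with [LS] and [V], we obtain:

**Corollary 3.3.** *The group $SL_3(\mathbb R)$ satisfies $CV_p=PM_p$ for every $1<p<\infty$, although it has neither the AP nor any of the $p$-approximation properties.*

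The Figà-Talamanca–Herz algebra $A_p(G)$ consists of the functions
$$u(g)=\sum_i\langle\lambda_p(g)f_i,h_i\rangle,\qquad\sum_i\|f_i\|_p\|h_i\|_{p'}<\infty,$$
with the quotient norm. By construction its dual is $PM_p(G)$.

**Corollary 3.4.** *Under the assumption of Theorem 3.1, the formula $\langle T,u\rangle=\sum_i\langle Tf_i,h_i\rangle$ identifies $CV_p(G)$ isometrically with $A_p(G)^*$. Moreover*
$$\|u\|_{A_p}=\sup\Big\{\Big|\int_Guf\,dg\Big| : f\in C_c(G),\ \|\lambda_p(f)\|\le1\Big\}.$$

*Proof.* The first assertion restates the equality in Theorem 3.1(i). For the second, that theorem and 2.1(a) show that the operators in question are weak\* dense in the unit ball of $A_p(G)^*$. ∎

**Corollary 3.5 (Bicommutant theorem).** *For $\Gamma$ as in Corollary 3.2, the weak\* closed span of $\lambda_p(\Gamma)$ is the bicommutant of $\lambda_p(\Gamma)$. Every closed subspace of $L^p(\Gamma)$ that is stable under left translations is stable under all convolvers.*

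*Proof.* The bicommutant contains $PM_p(\Gamma)$. It is contained in $CV_p(\Gamma)$, because right translations commute with left translations. For the second assertion, the operators preserving a given closed subspace form a weak\* closed linear space. ∎

**Corollary 3.6.** *Let $\mathbf G$ be a connected semisimple group over a global field, of absolute rank at most $\max(p,p')$. Then $\Gamma=\mathbf G(\mathbb A)$ satisfies $CV_p(\Gamma)=PM_p(\Gamma)$.*

*Proof.* The group $\Gamma$ is an increasing union of open subgroups $\Gamma_n$, each the product of finitely many local groups and a compact group. The equality holds for compact groups [H2], hence for $\Gamma_n$ by Theorem 3.1(ii).

Let $T\in CV_p(\Gamma)$ and put $T_n=\sum_C1_CT1_C$, where $C$ runs over the cosets $\Gamma_nx$. Then $\|T_n\|\le\|T\|$. Use right translations to identify $L^p(\Gamma)$ with $\ell^p(\Gamma_n\backslash\Gamma;L^p(\Gamma_n))$. Then $T_n$ becomes $1\otimes A_n$ with $A_n\in CV_p(\Gamma_n)=PM_p(\Gamma_n)$. By 2.1(d), $T_n\in PM_p(\Gamma)$.

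If $f$ is supported in $\Gamma_n$, then $T_nf=1_{\Gamma_n}Tf$. So $T_n\to T$ strongly, and we conclude by 2.1(a). ∎

## 4. The constant term of the Abel factor

### 4.1. Definition of the constant term

**Definition 4.1.** For $\varepsilon>0$, the *Abel factor* and its *constant term along $P$* are the functions
$$a_\varepsilon(y,x)=e^{-\varepsilon\sigma(yx^{-1})},\qquad a^P_\varepsilon(y,x)=e^{-\varepsilon|b(y)-b(x)|}.$$
The *defect* is
$$\beta(y,x)=\sigma(yx^{-1})-b(y)+b(x).$$

The function $a_\varepsilon^P$ is right $N$-invariant in each variable, and it agrees with $a_\varepsilon$ when $x\in P$ and $y\in M^+x$. This explains the name. Multiplying a kernel by $a_\varepsilon$ preserves its invariance under $G$, whereas multiplying by $a_\varepsilon^P$ preserves its boundedness. Our task is to compare the two operations.

**Lemma 4.2.** *Let $\eta>0$ and $0<\varepsilon\le\eta/2$. Then*
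$$|a_\varepsilon-a_\varepsilon^P|\le\frac{2\varepsilon}{\eta}\,a_\varepsilon\,e^{\eta|\beta|}.$$

*Proof.* Put $d=b(y)-b(x)$ and $\sigma=\sigma(yx^{-1})\ge0$. Then $\big|\sigma-|d|\big|\le|\sigma-d|=|\beta|$. Hence
$$|a_\varepsilon-a^P_\varepsilon|=a_\varepsilon\big|1-e^{\varepsilon(\sigma-|d|)}\big|\le a_\varepsilon\,\varepsilon|\beta|\,e^{\varepsilon|\beta|}.$$
Now use $|\beta|\le(2/\eta)e^{\eta|\beta|/2}$. ∎

### 4.2. Averages of the defect

We need one estimate with the source $x$ fixed and one with the target $y$ fixed.

**Proposition 4.3.** *Let $0<s<1/2<u<1$. There are constants $C_s,C_u$ such that, for all $g,x,y\in G$,*
$$\int_Ke^{s\beta(gkx,\,x)}\,dk\le C_s,\tag{4.1}$$
$$\int_Ke^{-u\beta(y,\,g^{-1}ky)}\,dk\le C_u\,e^{-\sigma(g)}.\tag{4.2}$$

*Proof.* By (2.2), the first integral equals $e^{s\sigma(g)}\varphi_s(g)$, and the second equals $e^{-u\sigma(g)}\varphi_u(g^{-1})$. Proposition 6.1(i) gives
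$$\varphi_s(g)\le C_se^{-s\sigma(g)},\qquad\varphi_u(g^{-1})\le C_ue^{-(1-u)\sigma(g)}.$$
Both estimates follow. ∎

## 5. Proof of the Main Theorem

In 5.1–5.3 we assume that $1<p<2$. The rank of $G$ is arbitrary until 5.4.

### 5.1. A uniform estimate for admissible kernels

**Theorem 5.1.** *There are constants $\eta>0$ and $C>0$, depending only on $G$ and $p$, with the following property. Let $t$ be an admissible kernel, and let $\theta$ be a bounded measurable function on $G\times G$. Suppose that*
$$|\theta(y,x)|\le\omega(yx^{-1})\,e^{\eta|\beta(y,x)|}$$
*for a measurable bi-$K$-invariant function $\omega\ge0$. Then*
$$\|t[\theta]\|\le C\,|t|_p\Big(\int_G\omega(g)^{p'}e^{-\sigma(g)}\,dg\Big)^{1/p'}.$$

*Proof.* Since $p<p'$, we can choose $\gamma$ with
$$\frac1{2p'}<\gamma<\min\Big(\frac1{2p},\frac1{p'}\Big).$$
Then $s=p\gamma$ lies in $(0,1/2)$. Choose $\eta>0$ so small that both numbers $u_\pm=p'(\gamma\pm\eta)$ lie in $(1/2,1)$.

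Let $f\in C_c(G;E)$, and let $h\in L^{p'}(G)$ be nonnegative. Substituting $y=gx$ and writing $\beta=\beta(gx,x)$, we have
$$\int_G\|t[\theta]f(y)\|\,h(y)\,dy\le\iint\Big(\tau_{f(x)}(g)\,e^{\gamma\beta}\Big)\Big(\omega(g)\,e^{\eta|\beta|-\gamma\beta}\,h(gx)\Big)\,dg\,dx .$$
By Hölder's inequality this is at most $I_1^{1/p}I_2^{1/p'}$, where
$$I_1=\iint\tau_{f(x)}(g)^p\,e^{s\beta(gx,x)}\,dg\,dx,$$
$$I_2=\iint\omega(g)^{p'}e^{p'(\eta|\beta|-\gamma\beta)}\,h(gx)^{p'}\,dg\,dx .$$

The function $\tau_{f(x)}$ is right $K$-invariant. So in $I_1$ we may replace $g$ by $gk$ and average over $k\in K$. By (4.1),
$$I_1\le C_s\int_G\|\tau_{f(x)}\|_p^p\,dx\le C_s\,|t|_p^p\,\|f\|_p^p .$$

In $I_2$ we use $e^{p'(\eta|\beta|-\gamma\beta)}\le e^{-u_+\beta}+e^{-u_-\beta}$ and return to the variable $y=gx$. This gives
$$I_2\le\sum_\pm\iint\omega(g)^{p'}e^{-u_\pm\beta(y,\,g^{-1}y)}\,h(y)^{p'}\,dg\,dy .$$
The function $\omega$ is left $K$-invariant. So we may replace $g$ by $k^{-1}g$ and average over $k\in K$. By (4.2),
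$$I_2\le(C_{u_+}+C_{u_-})\,\|h\|_{p'}^{p'}\int_G\omega^{p'}e^{-\sigma}\,dg .$$
Taking the supremum over $\|h\|_{p'}\le1$ proves the theorem. ∎

We fix this $\eta$, and put $\varepsilon_0=\min(1,\eta/2)$.

### 5.2. The difference between the Abel factor and its constant term

**Corollary 5.2.** *There is a constant $C$, depending only on $G$ and $p$, such that for every admissible kernel $t$ and every $0<\varepsilon\le\varepsilon_0$,*
$$\|t[a_\varepsilon-a_\varepsilon^P]\|\le C\,|t|_p\,\varepsilon^{1-r/p'}.\tag{5.1}$$
*If $H$ is trivial and $r\le p'$, the left side tends to $0$ as $\varepsilon\to0$.*

*Proof.* By Lemma 4.2, Theorem 5.1 applies with $\omega=(2\varepsilon/\eta)e^{-\varepsilon\sigma}$. By Proposition 6.1(ii),
$$\int_Ge^{-p'\varepsilon\sigma}e^{-\sigma}\,dg\le\int_Ge^{-(1+\varepsilon)\sigma}\,dg\le C'\varepsilon^{-r}.$$
This proves (5.1).

For the last assertion, put
$$\chi_n=\min\big(1,\max(0,n+1-\sigma)\big).\tag{5.2}$$
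This is a bi-$K$-invariant function in $C_c(G)$, equal to $1$ where $\sigma\le n$. When $E=\mathbb C$, dominated convergence gives $|(1-\chi_n)t|_p\to0$. So by (5.1), the contribution of $(1-\chi_n)t$ is small for large $n$, uniformly in $\varepsilon$.

For fixed $n$, the contribution of $\chi_nt$ is $O(\varepsilon)$. This follows from Theorem 5.1 with $\omega=(2\varepsilon/\eta)\chi_n$. ∎

### 5.3. The constant term as a wave packet

**Proposition 5.3.** *Let $t$ be an admissible kernel such that $t[1]$ is bounded. Then $\|t[a_\varepsilon^P]\|\le\|t[1]\|$ for all $\varepsilon>0$.*

*Proof.* For $\xi\in\mathbb R$, let $U_\xi$ be multiplication by $e^{i\xi b}$. These operators form a strongly continuous group of isometries of $L^p(G;E)$, and they preserve $C_c(G;E)$. Conjugating $t[1]$ by $U_\xi$ multiplies its kernel by $e^{i\xi(b(y)-b(x))}$. Now
$$a_\varepsilon^P(y,x)=\int_{\mathbb R}e^{i\xi(b(y)-b(x))}\,\frac{\varepsilon\,d\xi}{\pi(\varepsilon^2+\xi^2)}.$$
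So for $f\in C_c(G;E)$, Fubini's theorem gives
$$t[a^P_\varepsilon]f=\int_{\mathbb R}U_\xi\,t[1]\,U_{-\xi}f\;\frac{\varepsilon\,d\xi}{\pi(\varepsilon^2+\xi^2)}.$$
The measure in this formula is a probability measure, and the claim follows. ∎

### 5.4. End of the proof

For $p=2$, Theorem 3.1 follows from the commutation theorem and Kaplansky's density theorem.

By 2.1(c), the case $p>2$ follows from the case $p<2$. For the density assertion in (i), transposition gives density in the weak operator topology. This suffices, because the weak and strong closures of a convex set of operators coincide.

We may thus assume that $1<p<2$ and $r\le p'$. Let $H$ be as in (ii), and let $T\in CV_p(G\times H)$. Take $\phi\in C_c(G)$ with $\phi\ge0$ and $\int\phi=1$, and put
$$S=T\lambda(\phi*\phi).$$
Then $\|S\|\le\|T\|$, and $S\to T$ strongly as the support of $\phi$ shrinks to the identity. It is therefore enough to approximate $S$ for a fixed $\phi$. By Lemma 2.2, $S=t[1]$, where $t$ is admissible with values in $CV_p(H)=PM_p(H)$.

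*Step 1: the Abel means converge.* Put $S_\varepsilon=t[a_\varepsilon]$. Proposition 5.3 and Corollary 5.2 give
$$\|S_\varepsilon\|\le\|S\|+C\,|t|_p\,\varepsilon^{1-r/p'}\qquad(0<\varepsilon\le\varepsilon_0).\tag{5.3}$$
Since $r\le p'$, these norms are uniformly bounded. For $f\in C_c(G;E)$, Minkowski's inequality gives
$$\|Sf-S_\varepsilon f\|_p\le\int_G\big\|(1-e^{-\varepsilon\sigma})\,\tau_{f(x)}\big\|_p\,dx .$$
The right side tends to $0$ by dominated convergence. Hence $S_\varepsilon\to S$ strongly.

*Step 2: the Abel means are pseudomeasures.* With $\chi_n$ as in (5.2), put
$$S_{\varepsilon,n}=\int_G\chi_n(g)\,e^{-\varepsilon\sigma(g)}\,\big(\lambda_p(g)\otimes t(g)\big)\,dg .$$
By 2.1(d), the integrand takes its values in $PM_p(G\times H)$. So $S_{\varepsilon,n}\in PM_p(G\times H)$ by 2.1(b).

The kernel of $S_\varepsilon-S_{\varepsilon,n}$ is $(1-\chi_n)e^{-\varepsilon\sigma}t$. Theorem 5.1 therefore gives
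$$\|S_\varepsilon-S_{\varepsilon,n}\|\le C\,|t|_p\Big(\int_{\sigma>n}e^{-(1+p'\varepsilon)\sigma}\,dg\Big)^{1/p'}.$$
For fixed $\varepsilon$ this tends to $0$, by Proposition 6.1(ii). Thus $S_\varepsilon\in PM_p(G\times H)$.

By Step 1 and 2.1(a), $S$ lies in $PM_p(G\times H)$, and then so does $T$. This proves (ii). Taking $H$ trivial gives the equality in (i).

*Step 3: control of the norm.* Let $H$ be trivial and $T\ne0$. Proposition 5.3 and the last assertion of Corollary 5.2 give
$$\limsup_{\varepsilon\to0}\|S_\varepsilon\|\le\|S\|\le\|T\|.$$
By Steps 1 and 2, we can choose $\varepsilon_j\to0$ and $n_j\to\infty$ such that the functions $f_j=\chi_{n_j}e^{-\varepsilon_j\sigma}t\in C_c(G)$ satisfy
$$\lambda_p(f_j)\to S\ \text{ strongly},\qquad\limsup_j\|\lambda_p(f_j)\|\le\|T\|.$$
Multiplying the $f_j$ by scalars tending to $1$, we obtain $\|\lambda_p(f_j)\|\le\|T\|$. So $S$ lies in the strong closure described in (i), and hence so does $T$. The Main Theorem is proved. ∎

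**Remark 5.4.** The bound (5.3) depends on $\phi$ through $|t|_p$, so the Abel factors are not claimed to be uniformly bounded multipliers of $CV_p(G)$. The assumption on the rank serves only to keep the error term in (5.3) bounded.

## 6. Appendix: the $c$-function integral

We use three classical facts. See [He], Chapter I, §5 and Chapter IV, §6 in the Archimedean case, and [W], §§I.1, II.3 and II.4 in the non-Archimedean case. For a real algebraic group one reduces to the identity component, since $K$ meets every component.

**(A)** Write $\bar n\in k(\bar n)P$ with $k(\bar n)\in K$. For a suitable Haar measure on $\bar N$ and every continuous function $F$ on $K/(K\cap P)$,
$$\int_KF(k)\,dk=\int_{\bar N}F(k(\bar n))\,e^{-b(\bar n)}\,d\bar n .$$

**(B)** The function $b$ is bounded below on $\bar N$, and
$$\int_{\bar N}e^{-ub(\bar n)}\,d\bar n<\infty\qquad\text{for }u>1/2 .$$
This is the convergence of Harish-Chandra's integral for the $c$-function.

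**(C)** There is a constant $C$ such that, for every measurable bi-$K$-invariant function $F\ge0$,
$$\int_GF(g)\,dg\le C\int_{M^+}F(m)\,\delta(m)\,dm .$$

The following consequences are well known. We include the proof because we need (i) up to the walls of the chamber, with no polynomial factor.

**Proposition 6.1.** *(i) Let $0<s<1$ and $s\ne1/2$. Then*
$$\varphi_s(g)\le C_s\,e^{-\min(s,1-s)\,\sigma(g)}\qquad(g\in G).$$

*(ii) There is a constant $C$ such that*
$$\int_Ge^{-(1+\varepsilon)\sigma(g)}\,dg\le C\varepsilon^{-r}\qquad(0<\varepsilon\le1).$$

*Proof.* (i) We may take $g=m\in M^+$, so that $e^{\sigma(g)}=\delta(m)$. By (2.1),
$$b(m\,k(\bar n))=b(m\bar n)-b(\bar n)=b(m\bar nm^{-1})+\log\delta(m)-b(\bar n).$$
So (A) gives
$$\varphi_s(m)=\delta(m)^{-s}\int_{\bar N}e^{-sb(m\bar nm^{-1})}\,e^{-(1-s)b(\bar n)}\,d\bar n .$$

If $s<1/2$, then by (B) the first factor of the integrand is uniformly bounded and the second is integrable. This gives $\varphi_s(m)\le C_s\delta(m)^{-s}$.

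If $s>1/2$, the second factor is bounded. Conjugation by $m$ multiplies the Haar measure of $\bar N$ by $\delta(m)^{-1}$. So the integral of the first factor is $\delta(m)\int_{\bar N}e^{-sb}\,d\bar n$, which is finite by (B). This gives $\varphi_s(m)\le C_s\delta(m)^{s-1}$.

(ii) By (C), the integral is at most $C\int_{M^+}\delta(m)^{-\varepsilon}\,dm$. The map $\mu$ has compact kernel, and its image is either $\mathfrak a$ or a lattice in $\mathfrak a$. The function $\log\delta$ is the composite of $\mu$ with the sum of the positive roots, counted with multiplicities.

Since $G$ is semisimple, that linear form is bounded below on the closed chamber by $c\|\cdot\|$ for some $c>0$. The integral of $e^{-c\varepsilon\|\cdot\|}$ over $\mathfrak a$, and its sum over a lattice, are both $O(\varepsilon^{-r})$. ∎

## References

[C] M. Cowling, *The predual of the space of convolutors on a locally compact group*, Bull. Austral. Math. Soc. 57 (1998).

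[CMS] M. Cowling, S. Meda, A. G. Setti, *An overview of harmonic analysis on the group of isometries of a homogeneous tree*, Exposition. Math. 16 (1998).

[DS] M. Daws, N. Spronk, *On convoluters on $L^p$-spaces*, Studia Math. 245 (2019).

[DO] P. Delorme, E. M. Opdam, *The Schwartz algebra of an affine Hecke algebra*, arXiv preprint, December 2003. Section numbers refer to this version.

[De] A. Derighetti, *Convolution Operators on Groups*, Springer, 2011.

[HL] U. Haagerup, T. de Laat, *Simple Lie groups without the Approximation Property*, Duke Math. J. 162 (2013).

[He] S. Helgason, *Groups and Geometric Analysis*, Academic Press, 1984.

[H1] C. Herz, *Sur le phénomène de Kunze–Stein*, C. R. Acad. Sci. Paris Sér. A 271 (1970).

[H2] C. Herz, *Harmonic synthesis for subgroups*, Ann. Inst. Fourier 23 (1973).

[I] A. D. Ionescu, *An endpoint estimate for the Kunze–Stein phenomenon and related maximal operators*, Ann. of Math. 152 (2000).

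[LS] V. Lafforgue, M. de la Salle, *Noncommutative $L^p$-spaces without the completely bounded approximation property*, Duke Math. J. 160 (2011).

[V] I. Vergara, *The $p$-approximation property for simple Lie groups with finite center*, J. Funct. Anal. 273 (2017).

[W] J.-L. Waldspurger, *La formule de Plancherel pour les groupes $p$-adiques (d'après Harish-Chandra)*, J. Inst. Math. Jussieu 2 (2003).
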